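\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Combining group actions on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every group with an acylindrically hyperbolic subgroup of index two is acylindrically hyperbolic. This answers the finite extension question of Minasyan and Osin for extensions by finite $2$-groups. We also prove that any finite set of generalized loxodromic elements of a group is loxodromic in a single acylindrical action. Both results follow from a theorem that merges two unrelated actions on quasi-trees into one action on a hyperbolic space.
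\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{1.1. Finite extensions of acylindrically hyperbolic groups.}
Throughout the paper, groups act by isometries. Abbott, Hume, and Osin \cite{AHO} asked when an action of a subgroup $H\le G$ on a metric space extends to an action of $G$. They proved that it always does if $H$ is hyperbolically embedded in $G$. They also observed that it need not if $H$ has index two.

\begin{ex}[cf.\ \cite{AHO}]
Let $H=F(a,b)$ and let $G=H\rtimes\mathbb Z/2\mathbb Z$, where the involution interchanges $a$ and $b$. An action of $H$ in which $a$ is loxodromic and $b$ is elliptic does not extend to $G$, since $a$ and $b$ are conjugate in $G$.
\end{ex}

One may still hope that $G$ has \emph{some} good action on a hyperbolic space whenever $H$ does. A group is called \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osi16}. This property passes to subgroups of finite index. The converse is a basic open question of the theory, see \cite{MO} and \cite[Section 2.4]{Osi18}.

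\begin{q}[Minasyan--Osin]\label{Q}
Suppose that $G$ has an acylindrically hyperbolic subgroup of finite index. Is $G$ acylindrically hyperbolic?
\end{q}

The known positive results need additional assumptions on the subgroup. Balasubramanya \cite{Bal} treats groups with a largest acylindrical action. Hughes and Mart\'inez-Pedroza \cite{HM} give conditions under which a hyperbolically embedded collection is preserved by a quasi-isometry of pairs. Goldsborough, Hagen, Petyt, and Sisto \cite{GHPS} deal with well-behaved hierarchically hyperbolic groups. To our knowledge, the question was open for every non-trivial finite quotient $G/H$. Our first result makes no assumptions on the subgroup, not even countability.

\begin{thm}\label{main1}
Every group with an acylindrically hyperbolic subgroup of index two is acylindrically hyperbolic. More generally, if $H\lhd G$ is acylindrically hyperbolic and $G/H$ is a finite $2$-group, then $G$ is acylindrically hyperbolic.
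\end{thm}

We do not answer Question \ref{Q} in full. In particular, the case $G/H\cong\mathbb Z/3\mathbb Z$ remains open.

\paragraph{1.2. Combining actions.}
An action of a subgroup of index two has a conjugate action, and the two may be unrelated. The same difficulty appears within a single group. An element is \emph{generalized loxodromic} if it is loxodromic for some acylindrical action of the group on a hyperbolic space. Osin \cite{Osi16} asked whether one such action can serve all generalized loxodromic elements of a finitely generated group, and Abbott \cite{Abb} gave a counterexample. We show that finitely many elements can always be served at once.

\begin{thm}\label{main2}
Let $g_1,\dots,g_n$ be generalized loxodromic elements of a group $G$. Then $G$ has an acylindrical action on a hyperbolic space in which all $g_i$ are loxodromic.
\end{thm}

In general, solvability of the extension problem for each member of a collection of subgroups does not imply solvability for the collection \cite[Section 3.1]{AHO}. Theorem \ref{main2} gives such an implication in an important case.

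\begin{cor}\label{cor}
Let $E_1,\dots,E_n$ be pairwise non-conjugate infinite virtually cyclic subgroups of $G$. If $E_i\h G$ for every $i$, then $\{E_1,\dots,E_n\}\h G$. In particular, any actions of $E_1,\dots,E_n$ on metric spaces have a common extension to $G$.
\end{cor}

All these results follow from a combination theorem. By a \emph{quasi-tree} we mean a connected graph quasi-isometric to a tree. The WPD condition is recalled in Section 2.1.

\begin{thm}\label{main3}
Let a group $G$ act on the disjoint union $X_1\sqcup X_2$ of two quasi-trees, possibly interchanging them. Let $H\le G$ be the subgroup preserving $X_1$ and $X_2$. Suppose that each of $a_1,\dots,a_m\in H$ is a loxodromic WPD element for the action of $H$ on one of $X_1$, $X_2$ and is elliptic on the other. Then $G$ acts on a hyperbolic graph so that all $a_i$ are loxodromic WPD elements.
\end{thm}

We obtain this graph from $X_1\times X_2$ by coning off a family of paths. As a model, consider a Euclidean quadrant with coordinates $s,t\ge0$. Collapsing the lines $s-t={\rm const}$ makes it hyperbolic and shortens neither axis. To imitate this, we give every axis in one factor a base point in the other factor, called its \emph{root}, and cone off staircase paths that flow away from the roots. For simplicial trees with trivial edge stabilizers, this is a form of cutting and pasting Dunwoody's tracks \cite{Dun}.

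In a quasi-tree every branching causes a bounded error, and these errors accumulate along long paths. The main point of the proof is that they can be paid for by the negative curvature of a disc diagram, provided the staircases turn with a fixed large delay. The resulting turning rule is a discrete analogue of the Gaussian thermostat, that is, of the geodesic flow of a Weyl connection \cite{Woj}. Our way of counting along axes is modelled on counting quasimorphisms and on separating cosets \cite{BF,HO}.

\section{Preliminaries}

\subsection{WPD elements}

Let $H$ act on a hyperbolic space $S$. A loxodromic element $a\in H$ is a \emph{WPD element} \cite{BF} if for every $\e>0$ and some (equivalently, every) $s\in S$, there is $n$ such that only finitely many $h\in H$ move both $s$ and $a^ns$ by at most $\e$. A group is acylindrically hyperbolic if and only if it is not virtually cyclic and has an action with a loxodromic WPD element \cite[Theorem 1.2]{Osi16}. Loxodromic elements of acylindrical actions are WPD.

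Two elements of infinite order are \emph{commensurable} in $H$ if some non-zero powers of them are conjugate in $H$. Being a loxodromic WPD element for a given action is a commensurability invariant. The following facts can be found in \cite[Section 6.1]{DGO}.

\begin{lem}\label{wpd}
Let $a_1,\dots,a_m$ be pairwise non-commensurable loxodromic WPD elements for an action of $H$ on a hyperbolic space $S$, and let $s_1,\dots,s_m\in S$.
\begin{enumerate}
\item[(a)] Each $a_i$ lies in a unique maximal virtually cyclic subgroup $E(a_i)$, which is the commensurator of $\langle a_i\rangle$.
\item[(b)] For every $\e$, the $\e$-neighborhoods of any two distinct sets of the form $hE(a_i)s_i$, $h\in H$, have intersection of uniformly bounded diameter.
\item[(c)] $\{E(a_1),\dots,E(a_m)\}\h H$.
\end{enumerate}
\end{lem}

We also need a special case of a theorem of Antol\'in, Minasyan, and Sisto.

\begin{thm}[{\cite[Theorem 7.1]{AMS}}]\label{AMS}
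Let $H$ be a group without non-trivial finite normal subgroups. Suppose that $H$ has a cobounded non-elementary acylindrical action on a hyperbolic space. If an automorphism of $H$ sends every loxodromic element to a commensurable element, then it is inner.
\end{thm}

\subsection{Actions on quasi-trees}

By a theorem of Kerr \cite{Kerr}, every quasi-tree admits a $(1,C)$-quasi-isometry to a simplicial tree for some $C$. Our quasi-trees come from the construction of Bestvina, Bromberg, and Fujiwara.

\begin{lem}\label{qt}
Let $a_1,\dots,a_m$ be loxodromic WPD elements for an action of $H$ on a hyperbolic space $S$. Let $b_1,\dots,b_n\in H$ be elements of infinite order, none of which is commensurable with any $a_i$. Then $H$ acts on a quasi-tree so that all $a_i$ are loxodromic WPD and all $b_j$ are elliptic.
\end{lem}

\begin{proof}
We may assume that the $a_i$ are pairwise non-commensurable. Fix $s\in S$ and let $\mathbf Y$ be the family of quasi-lines $hE(a_i)s$, each viewed as a copy of a Cayley graph of $E(a_i)$. Nearest point projections $\pi_Y$, $Y\in\mathbf Y$, satisfy the projection axioms; see \cite[Theorem H]{BBF} and \cite[Section 4.5]{DGO}. For every large $\Theta$, the construction of \cite{BBF} gives a space $\mathcal C_\Theta(\mathbf Y)$ quasi-isometric to a tree, on which the $a_i$ are loxodromic WPD \cite[Theorems A, B, H]{BBF}. It is obtained from the disjoint union of the members of $\mathbf Y$ by joining $\pi_Y(Z)$ to $\pi_Z(Y)$ with edges of fixed length whenever the projections of $Y$ and $Z$ to every other member are $\Theta$-close. Here the projection distances are first modified by a bounded amount.

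Let $b$ be one of the $b_j$. It moves both ends of a geodesic $[s,b^ks]$ by $\d(s,bs)$, so it moves every point of this geodesic by an amount bounded independently of $k$. If the projections of $s$ and $b^ks$ to some $Y\in \mathbf Y$ were far apart, the geodesic would run along $Y$ for a long time. Lemma \ref{wpd}(b) would then give $bY=Y$, making $b$ commensurable with some $a_i$. Hence these projections are close, uniformly in $Y$ and $k$.

Now let $Y=E(a_1)s$. If $\Theta$ is large, then for every $k\neq0$ there is an edge from $Y$ to $b^kY$ whose ends are uniformly close to $s$ and $b^ks$, respectively. Thus $b$ is elliptic. Finally, we replace $\mathcal C_\Theta(\mathbf Y)$ by the graph in which two of its points are adjacent if they are at distance at most $1$.
\end{proof}

\subsection{Diagrams in products of trees}

Let $T_1,T_2$ be simplicial trees. We give the square complex $T_1\times T_2$ the $\ell^1$-metric. An edge is \emph{horizontal} if it projects to an edge of $T_1$, and \emph{vertical} otherwise. A \emph{run} of an edge path is a maximal subpath whose edges have the same type, and its \emph{level} is its constant coordinate. Consecutive runs meet at \emph{corners}. A path without backtracking and with at most one corner is geodesic. Given a base point $y$ in a tree, we say that $o$ lies \emph{behind} $z$ if $z\in[y,o]$.

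Every closed edge path $\gamma$ bounds a disc diagram $\Delta\to T_1\times T_2$. We always take one with the minimal number of squares, so adjacent squares have different images. A \emph{corridor} is a maximal chain of squares glued along opposite sides. If it crosses horizontal edges, these edges all project to the same edge of $T_1$, and the corridor projects to a geodesic in $T_2$. The symmetric statement holds for vertical edges. In particular, both ends of every corridor are on $\partial\Delta$.

Suppose that $\gamma$ is simple, so that $\Delta$ is a topological disc. Let $n(v)$ be the number of squares at a vertex $v$. Horizontal and vertical edges alternate around $v$. We can therefore define an integer $k(v)\ge0$ as follows.
\begin{enumerate}
\item[--] If $v$ is interior, then $n(v)=4+2k(v)$.
\item[--] If $v$ is a boundary vertex other than a corner, then $n(v)=2+2k(v)$.
\item[--] A corner $v$ is either \emph{convex}, with $n(v)=1$ and $k(v)=0$, or \emph{concave}, with $n(v)=3+2k(v)$.
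\end{enumerate}
The combinatorial Gauss--Bonnet formula reads
\begin{equation}\label{GB}
\#\{\text{convex corners}\}-\#\{\text{concave corners}\}=4+2\sum_v k(v).
\end{equation}

\section{Staircases in products of trees}

Throughout this section we work under the assumptions of Theorem \ref{main3} and write $X=X_1\sqcup X_2$. We may assume that the $a_i$ are pairwise non-commensurable in $G$.

\subsection{Lines, marks, and roots}

For each $i$, fix the $E(a_i)$-orbit of a vertex in the component on which $a_i$ is loxodromic. Here $E(a_i)$ is taken in $H$. We call the $G$-translates of these orbits \emph{lines}. The stabilizer in $G$ of a line lies in $H$, so it is a conjugate of some $E(a_i)$. Thus it is virtually cyclic and has bounded orbits on the other component. Lemma \ref{wpd}(b) applies to the lines in each component.

The stabilizer of a line $\alpha$ acts properly and cocompactly on a simplicial line $\mathbb R_\alpha$. We choose these actions so that $G$ acts on $\bigsqcup_\alpha\mathbb R_\alpha$, and call the edges of $\mathbb R_\alpha$ the \emph{marks} of $\alpha$. Marks have finite stabilizers. Hence we can assign to each mark $e$ of $\alpha$, equivariantly, a non-empty finite set $B_e\subset\alpha$.

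We now enlarge $X$. For every line $\alpha$, choose equivariantly an orbit of vertices of its stabilizer in the other component, and join this bounded set to a new vertex $v_\alpha$. Call the result $X^\circ=X_1^\circ\sqcup X_2^\circ$. Attach an infinite ray to every vertex of $X^\circ$, and denote the new graph again by $X$. Its components are still quasi-trees. If the marks $e_n$ of $\alpha$ are numbered consecutively, then $\d(B_{e_m},B_{e_n})$ differs by a bounded amount from $\lambda_\alpha|m-n|$ for some $\lambda_\alpha>0$. After subdividing all edges of $X$, we may assume that $\lambda_\alpha\ge1$ for all $\alpha$.

By Kerr's theorem, there is a map $f\colon X\to T=T_1\sqcup T_2$ which is a $(1,C)$-quasi-isometry from each $X_i$ to a simplicial tree $T_i$. Let $\bar f$ be a quasi-inverse. Because of the rays, we may assume that $T$ has no leaves. For $g\in G$ and $x\in T$ we write $gx=f(g\bar f(x))$. Let $T_i^\circ$ be the convex hull of $f(X_i^\circ)$, and put
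$$\Pi=T_1\times T_2,\qquad \Pi^\circ=T_1^\circ\times T_2^\circ.$$

We write $O(1)$ for quantities bounded in terms of the choices made so far. The maps $x\mapsto gx$ preserve distances, preserve $T_1^\circ\sqcup T_2^\circ$, and form an action, all up to an error $O(1)$. The image of a line $\alpha$ is $O(1)$-close to a bi-infinite geodesic $\bar\alpha\subset T$, and distinct geodesics $\bar\alpha,\bar\beta$ overlap in length $O(1)$. As $\lambda_\alpha\ge1$, we can assign to each mark $e$ of $\alpha$ an edge $p(e)$ of $\bar\alpha$ within $O(1)$ of $f(B_e)$, in a strictly monotone way. We call $p(e)$ the \emph{position} of $e$.

Fix an integer $r$ that is large compared with all the quantities $O(1)$ below. Let $N_e$ be the $r/2$-neighborhood of $B_e$ in $X$. The image under $f$ of any path passes within $O(1)$ of every point of the geodesic joining its ends, and the image of a geodesic stays within $O(1)$ of it. So for vertices $x,y$ of the tree containing $p(e)$ we have:
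\begin{enumerate}
\item[($*$)] If $\d([x,y],p(e))\ge 2r/3$, then $\bar f(x)$ and $\bar f(y)$ lie in the same component of $X\setminus N_e$. If they lie in the same component, then $\d([x,y],p(e))>r/3$.
\end{enumerate}
In particular, the two ends of the line of $e$ lie in distinct components of $X\setminus N_e$. We call these the \emph{sides} of $e$. Unlike positions, sides are exactly $G$-equivariant.

\begin{defn}
Let $I=[x,y]$ be a segment of $T$. We say that $e$ is a \emph{mark of $I$} if $\bar f(x)$ and $\bar f(y)$ lie on opposite sides of $e$, and both $x$ and $y$ are at distance at least $r$ from $p(e)$.
\end{defn}

\begin{lem}\label{marks}
Let $I=[x,y]$ be a segment of $T$.
\begin{enumerate}
\item[(a)] The positions of the marks of $I$ are distinct edges of $I$.
\item[(b)] Whether $e$ is a mark of $I$ depends only on the part of $I$ within distance $r$ of $p(e)$.
\item[(c)] If $I\subset\bar\alpha$, then the marks of $I$ are the marks of $\alpha$ positioned in $I$ at distance at least $r$ from its ends.
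\item[(d)] Let $g\in G$. If $e$ is a mark of $I$ at distance at least $3r/2$ from its ends, then $ge$ is a mark of $[gx,gy]$, and $p(ge)$ is $O(1)$-close to $gp(e)$. The order of such marks is preserved.
\end{enumerate}
\end{lem}

\begin{proof}
The first half of ($*$) gives (b). It also shows that the marks of $\alpha$ described in (c) are marks of $I$. By the second half, if a mark $e$ of a line $\beta$ is a mark of $I$, then $I$ contains the $r/3$-neighborhood of $p(e)$ in $\bar\beta$. Since overlaps have length $O(1)$, this gives the rest of (c). It also shows that marks of $I$ belonging to different lines are at least $r/3$ apart. Together with monotonicity of $p$, this proves (a).

The first assertion of (d) follows from equivariance of the sides and of the sets $B_e$. Two marks of different lines keep their order because they are far apart. Two marks of the same line keep their order because $p$ is monotone and the direction in which $I$ traverses that line is determined by the sides.
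\end{proof}

We fix the constants
$$L=20r,\qquad R=3L,\qquad W=10^4R,\qquad K=1000\,C_0W,$$
where $C_0\ge1$ depends only on $r$ and is determined in Proposition \ref{ineq}.

The \emph{root} $o_\alpha$ of a line $\alpha$, and of each of its marks, is the image under $f$ of the vertex at distance $W$ from $v_\alpha$ on the ray attached to $v_\alpha$. It lies in the tree that does not contain $\bar\alpha$, at distance $W+O(1)$ from $T_1^\circ\sqcup T_2^\circ$. Roots of distinct lines are at least $2W-O(1)$ apart, and $go_\alpha$ is $O(1)$-close to $o_{g\alpha}$.

\subsection{Regular staircases}

We use two versions of the following definition, because translation by an element of $G$ worsens the constants slightly.

\begin{defn}\label{stair}
Let $j\in\{1,2\}$. A \emph{$j$-regular staircase} is a finite edge path in $\Pi$ without backtracking, which lies in the $W/(2j)$-neighborhood of $\Pi^\circ$, and all of whose runs have length at least $jW$. Every corner $c$ is given a sign $t(c)=\pm1$, and every run $\rho$, with level $y$, is given the following data.
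\begin{enumerate}
\item[--] A \emph{carrier}: a geodesic extending the projection of $\rho$ by $jr$ at each end. The \emph{marks of $\rho$} are the marks of the carrier positioned on $\rho$.
\item[--] A \emph{cross}: a geodesic of length $2jr$ with midpoint $y$, whose halves are labelled $+1$ and $-1$.
\item[--] A function $s_\rho$ from the sphere of radius $L/j$ about $y$ to $\{\pm1\}$. We extend it by giving the value $s_\rho(z)$ to all points behind $z$. The \emph{sign} $\sgn(e)$ of a mark $e$ of $\rho$ is the value of $s_\rho$ at its root.
\end{enumerate}
These data must satisfy three conditions.
\begin{enumerate}
\item[(S$_1$)] Let runs $\rho$ and $\rho'$ meet at a corner $c$, in either order. Then the carrier of $\rho'$ contains the cross of $\rho$, the projection of $\rho'$ contains the half labelled $t(c)$, and $s_\rho$ takes the value $t(c)$ at the far end of this projection.
\item[(S$_2$)] Suppose that $\rho$ has two corners of the same sign $t$. Let $z$ be a point of the sphere such that the marks of $\rho$ with roots behind $z$ outnumber the other marks of $\rho$ by at least $K/10$. Then $[y,z]$ contains the half of the cross labelled $-t$.
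\item[(S$_3$)] Let $P$ be a counter to which, as we move along the path, we add $\sgn(e)$ at every mark $e$ and $Kt(c)$ at every corner $c$. For a suitable initial value, $|P|\le0.51K$ at all times.
\end{enumerate}
\end{defn}

One should think of $+1$ and $-1$ as left and right. Condition (S$_3$) says that the path turns away from the roots, making a quarter turn for every $K$ units of imbalance. It implies that the values of $P$ just before and just after a corner $c$ have the form
\begin{equation}\label{Pc}
P^\pm=q\pm \tfrac12Kt(c),\qquad |q|\le0.01K.
\end{equation}

\begin{lem}\label{transfer}
For every $2$-regular staircase $\sigma$ and every $g\in G$, there is a $1$-regular staircase at Hausdorff distance $O(1)$ from $g\sigma$.
\end{lem}

\begin{proof}
Replace each carrier and each cross $[x,x']$ by $[gx,gx']$. Let $\rho$ be a run with level $y$. The middle part of its new cross, of radius $1.9r$, lies in the new carriers of the adjacent runs. By Lemma \ref{marks}(b), the old carriers of these runs have the same marks within distance $r/3$ of $y$. By Lemma \ref{marks}(a,d), there is a vertex $y'$ of the new cross, $O(1)$-close to $gy$, which divides the translates of these marks exactly as $y$ divides the original ones. We take $y'$ as the new level. We choose the two endpoints of the new path in the same way, and then shorten the carriers and crosses to the required lengths.

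By Lemma \ref{marks}(b,d), applied to $g$ and $g^{-1}$, the marks of each new run $\rho'$ are precisely the $g$-translates of the marks of $\rho$, in the same order. Keep the signs of the corners and the labels of the halves. For $\d(y',z)=L$, set $s_{\rho'}(z)=s_\rho(g^{-1}z)$. If $o$ is behind $z$, then $g^{-1}o$ and $g^{-1}z$ are behind the same point of the sphere of radius $L/2$ about $y$. Hence the signs of marks are preserved, and (S$_1$)--(S$_3$) are inherited from $\sigma$.
\end{proof}

A \emph{root run} of a line $\alpha$ is a geodesic path in $\Pi$ with constant level $o_\alpha$ that projects into $\bar\alpha$. Its carrier is its extension by $r$ along $\bar\alpha$ at each end. By Lemma \ref{marks}(c), all its marks belong to $\alpha$, and their number grows linearly with its length.

An \emph{arc} is either a root run or a subpath of a $1$-regular staircase. Arcs of length at most $W$ are geodesic. An arc is \emph{trimmed} if its first and last runs have length at least $20R$.

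\subsection{The main inequality}

A simple closed edge path in $\Pi$ is \emph{separated} if any two of its vertices at distance at most $R$ in $\Pi$ are joined by a subpath of length at most $3R$.

\begin{prop}\label{ineq}
There is a constant $C_0$, depending only on $r$, with the following property. Let $\gamma$ be a separated simple closed path containing $N$ trimmed arcs without common edges. Let $\ell$ be the number of edges of $\gamma$ outside these arcs, $\varkappa$ the number of corners of $\gamma$ not interior to these arcs, and $M$ the number of marks on those arcs that are root runs. Then
$$M+4K\le \varkappa K+1.1NK+C_0\ell.$$
\end{prop}

\begin{proof}
Let $\Delta$ be a diagram for $\gamma$. We define a flux through $\partial \Delta$, bound it from above using (S$_3$) and (\ref{GB}), and bound it from below by pairing the two ends of each corridor. Below, an \emph{inner corner} is a corner interior to one of the $N$ arcs.

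\smallskip
\emph{Step 1. The flux.} An edge of $\gamma$ is \emph{good} if it lies in one of the arcs, at distance at least $5R$ along the arc from its ends. At most $\ell+10RN$ edges are not good. The corridor starting at a good edge has length greater than $R$. Otherwise, by separation, its two ends would lie on a short subarc, which would be a geodesic containing two edges with the same projection.

Let $\e$ be a good edge of a run with level $y$. Its corridor projects to a geodesic starting at $y$. Let $z(\e)$ be the point of this geodesic at distance $L$ from $y$. If $\e$ carries no mark, put $\varphi(\e)=0$. Otherwise put $\varphi(\e)=1$ if the root of the mark is behind $z(\e)$, and $\varphi(\e)=-1$ if it is not. Let $\Phi$ be the sum of $\varphi$ over all good edges.

Marked good edges of root runs have $\varphi=-1$. If both ends $\e,\e'$ of a corridor are good and carry the same mark, then
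\begin{equation}\label{pair}
\varphi(\e)+\varphi(\e')\ge0.
\end{equation}
Indeed, the corridor projects to a geodesic longer than $2L$, so the point of this geodesic closest to the root is at distance at least $L$ from one of its ends.

\smallskip
\emph{Step 2. Singular vertices.} Let $v$ be a vertex between two good edges of the same run. If $k(v)>0$, we call $v$ \emph{singular} and let it be its own \emph{witness}. If $k(v)=0$, we follow the straight edge path that enters $\Delta$ at $v$. By separation, it does not reach $\partial\Delta$ within $L$ steps. If it meets a vertex with $k>0$ within $L$ steps, we again call $v$ singular, and the first such vertex is its witness. If $v$ is not singular, the two corridors next to $v$ are adjacent for $L$ steps, so $z(\cdot)$ does not change at $v$.

The \emph{zone} of an inner corner is its closed $4R$-neighborhood in $\gamma$. The corner is \emph{dirty} if its zone contains a singular vertex, and \emph{clean} otherwise. Let $m$ be the number of singular vertices outside the zones, $d$ the number of dirty corners, and $d_+$ the number of dirty convex corners.

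Take the $m$ singular vertices outside the zones, together with one singular vertex from each dirty zone. Their witnesses are distinct. Indeed, two vertices with a common witness are within $2L\le R$ of each other, so they lie on one run or in one zone. Distinct vertices of one run have distinct witnesses, as their coordinates along the run differ. Thus
\begin{equation}\label{kprime}
k':=\sum_vk(v)-d_+\ \ge\ m+(d-d_+).
\end{equation}
Put $\tau(c)=1$ if $c$ is a clean convex corner, and $\tau(c)=-1$ for all other inner corners. By (\ref{GB}),
\begin{equation}\label{tau}
\sum_c\tau(c)\ge 4+2k'-\varkappa.
\end{equation}

\smallskip
\emph{Step 3. The upper bound.} For an edge $\e$ in a zone, let $z'(\e)$ be the value of $z$ on the first edge of the same run outside that zone. For the other good edges let $z'=z$. Then $z'=z$ outside the dirty zones, and along a run $z'$ changes only at the $m$ singular vertices outside the zones. Define $\varphi'$ as $\varphi$ was defined, using $z'$ in place of $z$. The sums of $\varphi$ and $\varphi'$ differ by at most $16Rd$.

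For a good edge $\e$ of a staircase run $\rho$, put $s(\e)=s_\rho(z'(\e))$. If $\e$ carries a mark $e$, then
\begin{equation}\label{dom}
\varphi'(\e)\le s(\e)\sgn(e),
\end{equation}
because $\varphi'(\e)=1$ implies $\sgn(e)=s(\e)$. We sum the right-hand side by parts along the good part of each staircase arc, using the counter $P$. The two ends together contribute at most $1.02K$, and so does each change of $s$ inside a run. Let $s^-$ and $s^+$ be the values of $s$ before and after an inner corner $c$. By (\ref{Pc}), this corner contributes
$$s^-P^--s^+P^+=q(s^--s^+)-\tfrac12Kt(c)(s^-+s^+).$$

Call $c$ \emph{tight} if $s^-=s^+=\tau(c)t(c)$. A tight corner contributes exactly $-K\tau(c)$. Every clean convex corner is tight. Indeed, the corridor from the edge of either run at $c$ follows the other run for $L$ steps, so (S$_1$) applies. A corner that is not tight therefore has $\tau(c)=-1$, and it contributes at most $0.02K=-K\tau(c)-0.98K$. Let $n$ be the number of such corners.

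Consider a run that joins two tight corners and on which $z'$, and hence $s$, is constant. Call it \emph{perfect} if $[y,z']$ contains the half of its cross labelled $s$, and \emph{wasteful} otherwise. If one of its corners has $\tau=1$, then $[y,z']$ follows the adjacent run, and the run is perfect. So both corners of a wasteful run have $\tau=-1$ and sign $-s$. By (S$_2$), the sum of $\varphi'$ over such a run is less than $K/10$. By (\ref{Pc}), the sum of the right-hand sides of (\ref{dom}) over it is at least $0.98K$. Each wasteful run thus improves our estimate by $0.88K$. Let $w$ be the number of wasteful runs.

Altogether,
$$\Phi\le 1.02K(N+m)-K\sum_c\tau(c)-0.88K(n+w)+16Rd-M+10RN.$$
Put $Q=k'+n+w+N$. Using (\ref{kprime}) and (\ref{tau}), we obtain
\begin{equation}\label{upper}
\Phi\le(\varkappa-4)K-M+1.02KN-0.88K(Q-N)+16Rd+10RN.
\end{equation}

\smallskip
\emph{Step 4. All defects are bounded in terms of $Q$.} The staircase arcs contain at most $2N+2n+m+w\le2Q$ runs that are not perfect. So at most $4Q$ inner corners belong to such runs.

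Let $c$ be a dirty convex corner between two perfect runs. On either run, the corridor next to $c$ starts along the half of the cross labelled $t(c)$, since $c$ is convex. The corridor just outside the zone starts along the other half, since $c$ is tight and $\tau(c)=-1$. Hence each of the two runs has a vertex with $k>0$ in the zone. These are two distinct witnesses, whereas (\ref{kprime}) uses only one for this zone. So there are at most $k'$ such corners. It follows that $d_+\le5Q$ and
\begin{equation}\label{6Q}
d\le\sum_vk(v)\le6Q.
\end{equation}

\smallskip
\emph{Step 5. The lower bound.} Call a vertex of $\Delta$ \emph{bad} in each of the following cases:
\begin{enumerate}
\item[--] it has $k>0$;
\item[--] it is an endpoint of a boundary edge that is not good;
\item[--] it is an inner corner that is dirty or belongs to a run that is not perfect.
\end{enumerate}
Call a horizontal edge of $\Delta$ \emph{exposed} if a horizontal path of length at most $r$ joins it to a bad vertex. Exposed vertical edges are defined symmetrically. A vertex $v$ meets at most $k(v)+2$ edges of each type, so horizontal and vertical paths branch only at bad vertices. By Step 4, the number of exposed edges is at most $C_1(Q+\ell)$, where $C_1$ depends only on $r$.

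We claim that if a corridor crosses no exposed edge, its two ends included, then its ends carry the same mark or are both unmarked. Both ends are good. By Lemma \ref{marks}(b), it is enough to show that their carriers agree within distance $r$ of their common projection. Assume that the corridor crosses horizontal edges.

Given a horizontal edge that is not exposed and a direction along it, we define its \emph{trace}, a path in $T_1$. We follow horizontal edges of $\Delta$ for $r$ further steps and record their projections. We may get stuck earlier, necessarily at a vertex of a vertical run $\nu$ of one of the arcs. If $\nu$ is a root run, we stop. Otherwise we complete the trace to length $r$ along a half of the cross of $\nu$ that does not contain the last edge. If both halves qualify, we take the one labelled $+1$. The claim follows from two observations.

(i) \emph{The trace of a boundary edge follows its carrier.} The trace follows the run, unless it reaches a corner $c$. This corner is not bad. The carrier continues along the half labelled $-t(c)$ of the cross of the adjacent run $\nu$. If $c$ is convex, we get stuck at $c$, and the rule above chooses this half. If $c$ is concave, we continue along the side of the corridor starting at the edge of $\nu$ next to $c$. Since $c$ is clean and $\nu$ is perfect, this corridor follows the half labelled $s=-t(c)$.

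(ii) \emph{If the two horizontal sides of a square are not exposed, they have the same traces.} The traces follow the two sides of one corridor, so they agree as long as it continues. Suppose that it ends in fewer than $r$ steps, at an edge of a vertical run $\nu$. Consider an endpoint of this edge. Either we get stuck there, or it is a clean concave corner $c$ between perfect runs. In the second case, the corridor arrives along the half labelled $-t(c)$. The trace continues along the adjacent run, that is, along the half labelled $t(c)$, which is what the rule for getting stuck prescribes. So the two traces continue in the same way.

The claim and (\ref{pair}) give $\Phi\ge-2C_1(Q+\ell)$. Combining this with (\ref{upper}) and (\ref{6Q}), we get
$$M+4K\le\varkappa K+1.02KN-0.88K(Q-N)+C_0(Q+\ell)$$
for $C_0=2C_1+106R$. Since $Q\ge N$ and $K\ge100C_0$, the proposition follows.
\end{proof}

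\subsection{Staircases create no shortcuts}

We first apply the main inequality to a single staircase.

\begin{lem}\label{noreturn}
An arc whose endpoints are at distance at most $R_1=1000R$ has length at most $R_1$.
\end{lem}

\begin{proof}
Let $\sigma_0$ be a shortest counterexample. It is not geodesic, so it is part of a staircase and has at least three runs.

We first trim it. If both end runs have length at least $20R$, we do nothing. Otherwise we delete the shorter end run, and we delete the other one as well if its length is less than $40R$. Let $u<60R$ be the total length deleted. Both end runs now have length at least $u+20R$, and the endpoints are at distance at most $R_1+u$. Next, we delete the first or the last edge for as long as doing so decreases the distance between the endpoints. By minimality of $\sigma_0$, this happens at most $u$ times. We obtain a trimmed arc $\sigma$ with endpoints $p,q$ such that $R_1\le\d(p,q)\le R_1+60R$.

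Close $\sigma$ up by a geodesic $\eta$ from $q$ to $p$ with at most two runs, moving first in the same factor as the last run of $\sigma$. The closed path $\gamma=\sigma\eta$ has at most two corners outside the interior of $\sigma$.

We check that $\gamma$ is simple and separated. Pairs of vertices of $\sigma$ are handled by minimality, and pairs of vertices of $\eta$ cause no problem. Suppose that $z\in\eta$, $w\in\sigma$, and $\d(z,w)\le R$. By symmetry, assume that $z$ is at least as close to $p$ as to $q$, and that the first run of $\sigma$ is horizontal. Then $\d(p,w)<R_1$, so by minimality $w$ lies on one of the first two runs. Deleting the first edge of $\sigma$ does not bring $p$ closer to $q$. Hence the projections to $T_1$ of $\eta$ and of the first run have only one common point. As this run has length at least $20R$, the vertex $w$ lies on it, and $\d(z,w)=\d(z,p)+\d(p,w)$. This is what we need.

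Proposition \ref{ineq} now gives $4K\le2K+1.1K+2R_1C_0$, contrary to the choice of $K$.
\end{proof}

Let $A$ be a root run of a line $\alpha$. A \emph{detour} of $A$ is a path $\eta_0\sigma_1\eta_1\cdots\sigma_n\eta_n$ with the same endpoints as $A$, where the \emph{gaps} $\eta_i$ are geodesics and the $\sigma_i$ are arcs other than root runs of $\alpha$. Its \emph{cost} is
$$10Rn+\sum_{i=0}^n\max\{|\eta_i|,R\},$$
where $|\cdot|$ denotes length. Note that the cost does not depend on the lengths of the arcs.

\begin{prop}\label{detour}
There is a constant $C_2$ such that every root run with a detour of cost $c$ has length at most $C_2c$.
\end{prop}

\begin{proof}
We may assume that the root run $A$ is horizontal. Among its detours of least cost, take one with the least total length of arcs. If it has no arcs, then $|A|\le c$. Assume that $n\ge1$. We choose the first and last gaps to have at most two runs, with the vertical one next to $A$.

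Consider the points of $T_2$ whose geodesic to $T_2^\circ$ avoids the $W/3$-neighborhood of $o_\alpha$. They form a subtree. It contains the second coordinates of all the arcs, and hence those of all the gaps between arcs. So only the vertical runs of $\eta_0$ and $\eta_n$ come within $R$ of $A$, and each of them forms a geodesic with $A$.

To see that $A$ and the detour form a separated simple closed path, it remains to consider two vertices $z,w$ of the detour with $\d(z,w)\le R$. We compare the detour with the one obtained by joining $z$ to $w$ directly and straightening the resulting gap.
\begin{enumerate}
\item[--] No whole arc lies between $z$ and $w$, since otherwise the cost would decrease.
\item[--] If $z$ and $w$ lie on one gap or on one arc, the subpath between them is geodesic. For an arc, this follows from Lemma \ref{noreturn}.
\item[--] If they lie on consecutive arcs, the new gap costs $R$. By minimality, they are the ends of the old gap.
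\item[--] Suppose that $z$ lies on a gap and $w$ on an adjacent arc, with common endpoint $v\ne w$. Minimality gives $\d(z,v)<\d(z,w)$. So $z\neq w$ and $\d(v,w)\le2R$. By Lemma \ref{noreturn}, the subpath from $z$ to $w$ has length at most $3R$.
\end{enumerate}

We may assume that $|A|\ge20R$. Deleting at most $40R$ edges from each $\sigma_i$, we make it trimmed or empty. Now we apply Proposition \ref{ineq} to these arcs and $A$. The numbers $N$, $\ell$, and $\varkappa$ are bounded by a constant multiple of $c$. The same is therefore true of the number of marks of $A$, and hence of $|A|$.
\end{proof}

\subsection{Escaping from a diagram}

We have seen that staircases do not shorten root runs. We now show that there are enough of them to cross every diagram.

\begin{prop}\label{escape}
Let $\Delta$ be a diagram over $\Pi^\circ$, and let $v$ be a vertex at distance greater than $5W$ from $\partial\Delta$. Then some $2$-regular staircase starts within $W$ of the image of $v$ and ends within $10W$ of the image of $\partial\Delta$.
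\end{prop}

\begin{proof}
Orient $\Delta$. We construct a walk that starts in a square containing $v$, moves along midlines of corridors, and turns at centers of squares. Its straight pieces $\hat\rho_1,\hat\rho_2,\dots$ will have length at least $3W$. We first explain how such a walk determines a path $\rho_1\rho_2\cdots$ with the data of Definition \ref{stair}, and then say when to turn.

Left turns have sign $+1$ and right turns have sign $-1$. The constant coordinate $\hat y$ of a piece $\hat\rho$ is the midpoint of an edge. It divides its tree into two parts, corresponding to the left and the right of $\hat\rho$. Let $s_\rho$ be $+1$ on the left part and $-1$ on the right part. The \emph{middle marks} of $\hat\rho$ are the marks of the longest segment with vertex endpoints in its projection. We choose the level $y$ and the cross of $\rho$ as follows.
\begin{enumerate}
\item[--] Suppose that the turns at the two ends of $\hat\rho$ have different signs. Then the projections of the adjacent pieces form a geodesic through $\hat y$. We let $y$ be a vertex nearest to $\hat y$ and take the cross in this geodesic. The first and the last piece are treated in the same way, after extending geodesics arbitrarily.
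\item[--] Suppose that both turns have sign $t$. We choose a geodesic ray from $\hat y$ into the part with sign $-t$. If this part contains a point at distance $5r$ from $\hat y$ behind which lie the roots of more than half of the middle marks, we let the ray pass through it. We let $y$ be the vertex of the ray at distance $2r+\frac12$ from $\hat y$, and take the cross in the ray.
\end{enumerate}
The levels determine the runs $\rho_i$, and the crosses determine their carriers. At the two ends of the path, we move to a nearest vertex and extend the carrier arbitrarily. With the halves labelled in the natural way, (S$_1$) holds. The runs have length at least $2W$, and the path stays within $5r$ of the image of the walk. By Lemma \ref{marks}, the middle marks of $\hat\rho_i$ are marks of $\rho_i$, and $\rho_i$ has at most $8r$ other marks.

While we walk along $\hat\rho_i$, the runs $\rho_1,\dots,\rho_{i-2}$ and their carriers are already determined. Let $\tilde P$ be the sum of the following terms: $Kt$ for each turn made so far, the signs of all marks of $\rho_1,\dots,\rho_{i-2}$, and the signs of the middle marks of $\hat\rho_{i-1}$ and of the traversed part of $\hat\rho_i$. The turning rule is:
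\begin{quote}
as soon as the current piece has length at least $3W$ and $|\tilde P|\ge K/2$, make a turn whose sign is opposite to that of $\tilde P$.
\end{quote}
Once the walk comes within $5W$ of $\partial\Delta$, we go straight until the current piece has length at least $3W$, and stop.

Each step changes $\tilde P$ by at most $1$. Each turn changes it by $Kt$ plus a term of size at most $8r$. By induction, $|\tilde P|\le K/2+8r$ just after every turn, and $|\tilde P|\le K/2+4W$ at all times. The counter $P$ with initial value $0$ differs from $\tilde P$ by at most $20r$ at corresponding moments. This gives (S$_3$).

To check (S$_2$), let $\rho$, $t$, and $z$ be as in that condition. The marks with roots behind $z$ all have sign $s_\rho(z)$ and form a majority. By (\ref{Pc}), the sum of the signs of all marks of $\rho$ has sign $-t$. So $z$ lies in the part with sign $-t$. Since $K/10>8r$, the roots of more than half of the middle marks lie behind $z$. As $\d(\hat y,z)>5r$, the chosen ray follows $[\hat y,z]$ for a distance $5r$. Hence $[y,z]$ contains the half of the cross labelled $-t$.

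Finally, the walk stops. Otherwise it would make infinitely many turns and visit some square of $\Delta$ infinitely often. A $2$-regular staircase is $1$-regular after its data are restricted, so this would contradict Lemma \ref{noreturn}.
\end{proof}

\section{Proofs of the main results}

\subsection{The combination theorem}

\begin{proof}[Proof of Theorem \ref{main3}]
The group $G$ acts on $X_1^\circ\times X_2^\circ$, and elements outside $H$ interchange the factors. Let $\Gamma$ be obtained from the $1$-skeleton of this product by joining vertices $p,q$ whenever, for some $g\in G$, there is a $2$-regular staircase passing within $W$ of both $f(gp)$ and $f(gq)$. Then $G$ acts on $\Gamma$. Nearest point projection to $\Pi^\circ$, followed by $\bar f$, gives a coarsely Lipschitz map $\Pi\to\Gamma$. It sends the $G$-translates of $2$-regular staircases to uniformly bounded sets.

\smallskip
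\emph{The graph $\Gamma$ is hyperbolic.} Consider a geodesic triangle in $\Gamma$. For each of its edges $pq$, we can join $f(p)$ to $f(q)$ by a path in $\Pi^\circ$ that either has bounded length or stays uniformly close to a translate of a $2$-regular staircase. These paths form a loop made of three parts, whose images in $\Gamma$ are uniformly close to the corresponding sides. Fill the loop by a diagram $\Delta$ over $\Pi^\circ$. By Proposition \ref{escape}, every vertex of $\Delta$ is mapped within a uniform distance $D$ of the triangle.

Let $F_i$ be the union of the closed cells of $\Delta$ having a vertex mapped within $D$ of the $i$-th side. For large $D$, the sets $F_1,F_2,F_3$ cover $\Delta$, and $F_i$ contains the $i$-th part of the boundary. By Sperner's lemma they have a common point. Thus every geodesic triangle in $\Gamma$ has three uniformly close points, one on each side. This implies hyperbolicity \cite[Chapter 2, Proposition 21]{GH}.

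\smallskip
\emph{Each $a=a_i$ is loxodromic.} Let $\alpha$ be the line stabilized by $a$, say $\alpha\subset X_1$. Fix $x\in\alpha$ and let $p=(x,v_\alpha)$. For $h\in E(a)$, let $A_h$ be the root run of $\alpha$ whose projection joins the vertices of $\bar\alpha$ closest to $f(x)$ and $f(hx)$. Its endpoints are within $2W$ of $f(p)$ and $f(hp)$. By Lemma \ref{transfer}, a path of length $n$ from $p$ to $hp$ in $\Gamma$ gives a detour of $A_h$ whose cost is at most a constant multiple of $n+1$. By Proposition \ref{detour}, there is a constant $C_3$ such that
\begin{equation}\label{qi}
\d_X(x,hx)\le C_3\big(\d_\Gamma(p,hp)+1\big)\qquad\text{for all }h\in E(a).
\end{equation}
Hence $a$ is loxodromic on $\Gamma$.

\smallskip
\emph{The element $a$ is WPD.} Fix $\e>0$, and suppose that $g\in G$ moves both $p$ and $a^np$ by at most $\e$ in $\Gamma$. The set $gA_{a^n}$ is $O(1)$-close to a root run $A'$ of $g\alpha$. If $g\alpha\ne\alpha$, then $A'$ and the two short paths in $\Gamma$ give a detour of $A_{a^n}$ whose cost is bounded in terms of $\e$ alone. For large $n$ this contradicts Proposition \ref{detour}. So $g\in E(a)$, and (\ref{qi}) leaves only finitely many possibilities for $g$.
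\end{proof}

\subsection{Finite extensions and generalized loxodromic elements}

\begin{proof}[Proof of Theorem \ref{main1}]
A finite $2$-group has a subnormal series with factors of order two, so we may assume that $[G:H]=2$. The group $H$ has a maximal finite normal subgroup \cite[Theorem 2.24]{DGO}. It is characteristic in $H$, hence normal in $G$. Quotients by finite normal subgroups and extensions with finite kernel preserve acylindrical hyperbolicity \cite[Section 2.4]{Osi18}. We may therefore assume that this subgroup is trivial. Then $H$ has trivial center, since the center of an acylindrically hyperbolic group is finite.

Fix $t\in G\setminus H$ and a cobounded non-elementary acylindrical action of $H$ on a hyperbolic space \cite[Theorem 1.2]{Osi16}. If conjugation by $t$ is an inner automorphism of $H$, then $G\cong H\times\mathbb Z/2\mathbb Z$ and we are done.

Otherwise, Theorem \ref{AMS} gives a loxodromic element $a\in H$ that is not commensurable in $H$ with $b=t^{-1}at$. By Lemma \ref{qt}, $H$ acts on a quasi-tree $X_1$ so that $a$ is loxodromic WPD and $b$ is elliptic. The group $G$ acts on $G\times_HX_1=X_1\sqcup tX_1$. The element $a$ acts on $tX_1$ as $b$ acts on $X_1$, so it is elliptic there. By Theorem \ref{main3}, $G$ acts on a hyperbolic graph with a loxodromic WPD element. Since $G$ is not virtually cyclic, it is acylindrically hyperbolic.
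\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that the $g_i$ are pairwise non-commensurable. We first show by induction on $n$ that they are all loxodromic WPD for one action. Suppose that this is known for $g_1,\dots,g_{n-1}$. Lemma \ref{qt} gives a quasi-tree $X_1$ on which these elements are loxodromic WPD and $g_n$ is elliptic. Applied to an action in which $g_n$ is loxodromic WPD, it also gives a quasi-tree $X_2$ with the roles reversed. Theorem \ref{main3} with $H=G$ completes the induction. By Lemma \ref{wpd}(c),
\begin{equation}\label{he}
\{E(g_1),\dots,E(g_n)\}\h G.
\end{equation}

By \cite[Theorem 5.4]{Osi16}, the relative generating set in (\ref{he}) can be chosen so that $G$ acts acylindrically on the relative Cayley graph. Consider the action of $G$ induced, with respect to this set, from geometric actions of the groups $E(g_i)$. By \cite[Section 4.3]{AHO}, it is an action on a hyperbolic space that extends these geometric actions. In particular, all $g_i$ are loxodromic. For such a relative generating set, induction preserves acylindricity \cite[Section 5]{ABO}.
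\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $g_i\in E_i$ of infinite order. It is generalized loxodromic by \cite[Theorem 1.4]{Osi16}. Hyperbolically embedded subgroups are almost malnormal, so $E(g_i)=E_i$. Since the $E_i$ are pairwise non-conjugate, the $g_i$ are pairwise non-commensurable, and (\ref{he}) applies. The extension problem is solvable for every finite hyperbolically embedded collection by \cite[Section 4.3]{AHO}.
\end{proof}

We end with two questions. Our argument uses that corridors of a minimal diagram project to geodesics. This fails in a product of three trees. Applying Theorem \ref{main3} repeatedly does not help, since it breaks the symmetry between the factors.

\begin{prob}
Is acylindrical hyperbolicity preserved under extensions by $\mathbb Z/p\mathbb Z$ for odd primes $p$?
\end{prob}

\begin{prob}
Suppose that $H_1\h G$, $H_2\h G$, and $H_1\cap g^{-1}H_2g$ is finite for all $g\in G$. Does it follow that $\{H_1,H_2\}\h G$?
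\end{prob}

\end{document}
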